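\documentclass{article}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{prop}{Proposition}[section]
\newtheorem{plem}[prop]{Lemma}

\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\acl}{acl}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bS}{\mathbf{S}}

\title{Groups definable in algebraically closed valued fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every group definable in an algebraically closed valued field, imaginaries
allowed, is shown to be built from a limit stably dominated group, a group
definable in the value group, a semisimple algebraic group and a finite group.
This holds in all characteristics and answers, for these fields, a question of
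Hrushovski and Rideau-Kikuchi. In residue characteristic zero the connected
stably dominated definable groups are shown to be subquotients of algebraic
groups, up to a finite kernel.
\end{abstract}

\section{Introduction}
Let $K$ be an algebraically closed valued field of any characteristic, with
value group $\Gamma$. In this paper definable sets may live in imaginary sorts.
Our main theorem is Proposition \ref{main}. It says that every definable group
$G$ has definable normal subgroups
\[ R\subset A\subset G'\subset G \]
such that $R$ is limit stably dominated, $A/R$ is definable in $\Gamma$,
$G'/A$ is the group of $K$-points of a semisimple algebraic group, and $G/G'$
is finite. We use \emph{limit stably dominated} in its strong sense: the group
is the union of a directed definable family of connected stably dominated
definable subgroups.

Acosta \cite{acosta} listed the one dimensional groups definable in the
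$p$-adic numbers, and Acosta and Hils \cite{acosta-hils} did the same for one
dimensional commutative groups in $K$. Beyond dimension one, the closest
earlier result is the following theorem of Hrushovski and Rideau-Kikuchi
\cite{HR}.

\begin{prop}\label{HR-abelian}
A commutative definable group has a definable limit stably dominated subgroup
with quotient internal to $\Gamma$.
\end{prop}

Simple groups show that this cannot hold for all groups. In the introduction
of \cite{HR} the authors ask instead, in the setting of metastable theories,
whether every definable group $G$ has a definable limit stably dominated
subgroup $H$ such that $H\backslash G/H$ is internal to $\Gamma$. Proposition
\ref{main} gives a positive answer for algebraically closed valued fields. The
earlier noncommutative results known to me concern special classes: stably
dominated subgroups of affine algebraic groups \cite{HR}, definably simple
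groups in the field sort \cite{GHM}, and definably semisimple groups in residue
characteristic zero \cite{HHP}. For a decomposition of groups in the field sort
of a $p$-adically closed field see \cite{PYZ}.

The second result, Proposition \ref{algebraic}, describes the pieces of $R$ in
residue characteristic zero. A connected stably dominated definable group is
then, modulo a finite subgroup, a quotient of a definable subgroup of an
algebraic group. The method of \cite{acosta} begins by mapping the group into
an algebraic group, which cannot be done for imaginary groups such as
$\OO/t\OO$. Here the algebraic group maps onto the given one. As in \cite{HP},
algebraic groups will come from Hrushovski's group configuration theorem, see
\cite[Chapter 5]{pillay}. Call $124$, $235$, $346$ and $156$ \emph{lines}.

\begin{prop}\label{configuration}
Let $M$ be an uncountable algebraically closed field and let $e_1,\dots,e_6$
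be finite tuples in an extension. Suppose that on each line every tuple is
algebraic over $M$ and the other two, and that all other triples are
algebraically independent over $M$. Then there are a connected algebraic group
$\bH$ over $M$ and independent generic points $h_1,h_2$ of $\bH$ such that
$h_1,h_2,h_1h_2$ are interalgebraic over $M$ with $e_1,e_2,e_4$ respectively.
\end{prop}

The plan is to find out when a stably dominated type generates a definable
subgroup, as in Zilber's indecomposability theorem. In Section
\ref{generation} we show that this property passes to group extensions. In
Section \ref{zero}, which is the core of the paper, we prove it in dimension
zero. No differentiation is used there, so wild ramification does no harm. In
Section \ref{positive} we show that semisimple algebraic groups are the only
obstruction, and in Section \ref{quotient} we construct $R$. Section
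\ref{residue-zero} proves the second result and is not needed for the first.

\section{Gauss types}\label{types}
From now on $K$ is a monster model, with valuation $v$, valuation ring $\OO$,
maximal ideal $\mm$ and residue field $k$. The valuation of a tuple is the
least valuation of its coordinates. The letters $M$ and $F$ denote small
elementary submodels containing the parameters under discussion. Recall that
$k$ and $\Gamma$ are stably embedded, as a pure algebraically closed field and
a pure divisible ordered group. We write $k(Me)=k\cap\dcl(Me)$, and similarly
$\Gamma(Me)$.

By \cite{HHM1} every imaginary $e$ is coded by a triple
$(\rho,\Lambda,w+\mm\Lambda)$, where $\rho$ is a tuple from $K$,
$\Lambda\subset K^m$ is a lattice and $w\in\Lambda$. We call $\rho$ the
\emph{field part} of $e$. The rest of the code has an open set of
representatives in a power of $K$, so it can be named without creating
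algebraic relations among given field elements. Thus
$\dim(e/M)=\operatorname{trdeg}(\rho/M)$ is well defined, and it gives the
usual additive dimension of definable sets \cite{gagelman}. The sets $k$,
$\Gamma$ and $K/\OO$ have dimension zero.

Given a definable group $G$ we fix $d\geq1$ such that $G$ is a definable image
of a subset of $K^d$. The same $d$ serves for its subquotients. By Abhyankar's
inequality, for $g\in G$,
\begin{equation}\label{abhyankar}
\operatorname{trdeg}(k(Mg)/k(M))\leq d,\qquad
\dim_{\mathbb Q}(\Gamma(Mg)/\Gamma(M))\leq d.
\end{equation}

A \emph{Gauss extension} of $M$ is a field $F=M(x)^{alg}$, where $x\in\OO^n$
has residues algebraically independent over $k(M)$. Then
$\Gamma(F)=\Gamma(M)$. If $e\in\dcl(F)$ then $\tp(e/M)$ is stably dominated.
Its unique global $M$-invariant extension $p$ is definable, and we call it a
\emph{Gauss type over $M$}. These are the strongly stably dominated types of
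\cite{HL}. We write $p\subset X$ when $p$ concentrates on $X$. Realizations of
a tensor product are called independent. The following facts are standard, see
\cite{HHM2} and \cite{simon}.
\begin{itemize}
\item[(G1)] Gauss types over $M$ are closed under tensor products and
$M$-definable images, and they lift along $M$-definable surjections. A
realization of $p|M$ realizes $p|M\gamma$ for every tuple $\gamma$ from
$\Gamma$.
\item[(G2)] A Gauss type $p$ commutes with every invariant type. For each
definable family of sets there is $l$ such that $p\subset X$ whenever a member
$X$ of the family contains $l$ independent realizations of $p|M$.
\item[(G3)] If $e\vDash p|M$, $M\subset M'$, and $k(Me)$ is algebraically
independent from $k(M')$ over $k(M)$, then $e\vDash p|M'$.
\end{itemize}

A \emph{chart} over $M$ is a set
\[ Z=\{(x,z)\in\OO^n\times\OO^m\mid P(x,z)=0,\
\det(\partial P/\partial z)\in\OO^\times\}, \]
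where $P$ is an $m$-tuple of polynomials over $\OO_M$ and the variety $\bar Z$
defined over $k$ by the reduced conditions is irreducible. By Hensel's lemma
the points with generic residue in $\bar Z$ form a complete Gauss type $q_Z$.
We call them generic. Also by Hensel's lemma, for $w=(x,z)\in Z$ and
$u\in\mm^n$ there is a unique point of $Z$ above $x+u$ with the same residue as
$w$. We denote it $w+u$.

Products of charts are charts. Being a chart is a definable condition on the
coefficients of $P$. The type $q_Z$ is uniformly definable, because
$q_Z\subset X$ says that $\res(X\cap Z)$ has Zariski dimension $n$.

\begin{plem}\label{charts}
Every Gauss type over $M$ is $f_*q_Z$ for a chart $Z$ and a definable map $f$,
both over $M$.
\end{plem}
\begin{proof}
The type is realized in $\dcl(F_0)$, for a subfield $F_0$ of a Gauss extension
which is finitely generated over $M$. Let $x\in F_0^n$ lift a separating
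transcendence basis of the residue field of $F_0$. The field $M(x)$ is
defectless \cite{kuhlmann}, so the extension of henselizations
$F_0^h/M(x)^h$ is unramified. It is therefore generated by a Hensel lift $z$ of
a primitive element of the residue extension. Then $(x,z)$ is generic in a
chart and $F_0\subset\dcl(Mxz)$.
\end{proof}

By a \emph{definable family} of Gauss types we mean the types $f_*q_Z$ with
$(Z,f)$ ranging over a finite union of definable families.

\begin{plem}\label{equality}
Equality of Gauss types is a definable condition in definable families. If
$f_*q_Z=f'_*q_{Z'}$, with everything over $M$, then some Gauss extension of $M$
contains $w\vDash q_Z|M$ and $w'\vDash q_{Z'}|M$ with $f(w)=f'(w')$.
\end{plem}
\begin{proof}
The set $V=\{(\res w,\res w')\mid f(w)=f'(w')\}\subset\bar Z\times\bar Z'$ is
constructible. The types are equal exactly when $V$ has a point whose two
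coordinates are each generic over $k(M)$. This says that an irreducible
component of the closure of $V$ dominates both factors, which is a definable
condition. Such a point lies in the residue field of a Gauss extension $F$, and
$w,w'$ can be found in $F$ because $F$ is a model.
\end{proof}

The next lemma replaces differentiation in Section \ref{zero}.

\begin{plem}\label{moving}
Let $\Delta$ be a convex subgroup of $\Gamma$. Let $W\supset\OO$ be the
corresponding valuation ring and $\pp=\{y\mid v(y)>\Delta\}$ its maximal ideal.
Let $w$ be generic over $M$ in a chart, $t\in\pp^n$, and $c$ a finite tuple
from $W$. Then there are $\tau\in\operatorname{Aut}(K/M)$ and a tuple $c'$ with
\[ \tau(w)=w+t,\qquad c\equiv c'\equiv\tau(c')\pmod{\pp}. \]
\end{plem}
\begin{proof}
The point $w+t$ is also generic, so $w\mapsto w+t$ defines an embedding of
valued fields $\tau:M(w)\to K$. By Hensel's lemma $w+t\equiv w$ modulo $\pp$.
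The valuation ring of $M(w)$ is a localization of $\OO_M[w]$, since a local
\'etale extension of a valuation ring is a valuation ring. So each nonzero
$y\in M(w)$ is an element of $M$ times a quotient of two elements of $\OO_M[w]$
of valuation $0$, and $\tau(y)/y\in1+\pp$. Thus $\tau$ preserves $W$ and
induces the identity on residues modulo $\pp$.

We extend $\tau$ keeping these two properties. A residue which is
transcendental over the residue field of the domain is added by choosing a lift
and sending it to itself. An extension to the algebraic closure of the domain
can be corrected so as to be the identity on residues, because the
decomposition group maps onto the automorphism group of the residue extension.
In this way the domain comes to contain some $c'\equiv c$. Since $\OO$ is the
inverse image of a subring of $W/\pp$, the map $\tau$ preserves $\OO$. By
quantifier elimination it extends to an automorphism.
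\end{proof}

We also need a form of the Baldwin--Saxl argument.

\begin{plem}\label{intersection}
If a Gauss type $p$ concentrates on each member of a definable family of
subgroups $L_c$, then it concentrates on their intersection.
\end{plem}
\begin{proof}
Otherwise take $a\vDash p|M$ and $c$ with $a\notin L_c$. Let $(a_i,c_i)$ be a
Morley sequence of an $M$-invariant extension of $\tp(a,c/M)$. By (G2),
$a_j\vDash p|Mc_i$ for $j\neq i$. So $a_j\in L_{c_i}$ exactly when $j\neq i$.
For finite $J$ we get that $\prod_{j\in J}a_j\in L_{c_i}$ exactly when
$i\notin J$, which contradicts NIP.
\end{proof}

\section{Generation of subgroups}\label{generation}
For Gauss types $p,q$ in a definable group, the convolution $p*q$ is the type
of the product of independent realizations. The group
$\Stab(q)=\{g\mid gq=q\}$ is definable by Lemma \ref{equality}.

A \emph{Gauss group} is a definable group $H$ with a Gauss type $p_H\subset H$
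invariant under left translations. Considering $a^{-1}b$ and $b^{-1}a$ for
independent $a,b$ shows that $p_H=p_H^{-1}$, so $p_H$ is also right invariant.
Every element of $H$ is a product of two realizations of $p_H|M$. Gauss groups
are exactly the connected stably dominated definable groups, by the following
lemma.

\begin{plem}\label{residue-group}
Let $H$ be a definable group with a left invariant stably dominated type $p_H$.
Over a suitable $M$ there is a definable homomorphism $\theta$ from $H$ onto a
connected algebraic group $\mathfrak h$ over $k$, of dimension at most $d$, such
that $a\vDash p_H|M$ whenever $\theta(a)$ is generic over $M$. In particular
$p_H$ is a Gauss type.
\end{plem}
\begin{proof}
By \cite[Section 4]{HR}, $p_H$ is stably dominated via a homomorphism to a
pro-definable stable group. By (\ref{abhyankar}) a definable quotient of this
group still dominates, and over a model such a quotient is an algebraic group
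over $k$. Let $\theta(a)$ be generic and $b\vDash p_H|Ma$. Then
$ab\vDash p_H|M$ and $\theta(ab)$ is generic over $Mb$. By domination
$ab\vDash p_H|Mb$, and so $a\vDash p_H|M$. Finally, an element $a$ with
$\theta(a)$ generic can be found in a Gauss extension.
\end{proof}

We say that Gauss types $p_1,\dots,p_l$ \emph{generate} a Gauss group $H$ if
$H$ is the smallest definable subgroup such that each $p_i$ concentrates on a
left coset of it. Call $p$ \emph{centered} if $p\subset cL$ implies
$p\subset L$, for all definable subgroups $L$. Put $p^{\pm}=p^{-1}*p$. This
type is centered, because $a^{-1}c=(a^{-1}b)(b^{-1}c)$. Also $p^\pm\subset L$
exactly when $p$ lies in a left coset of $L$.

A convolution of centered types is centered, and it concentrates on $L$ exactly
when all its factors do. So generation by $p_1,\dots,p_l$ is the same as
generation by the single type $p_1^\pm*\dots*p_l^\pm$.

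\begin{plem}\label{bound}
Let $p_1,\dots,p_l$ be centered.
\begin{enumerate}
\item If $q$ is a convolution of some of the $p_i$, with repetitions allowed,
and $p_i\subset\Stab(q)$ for all $i$, then the $p_i$ generate $\Stab(q)$.
\item If the $p_i$ generate a Gauss group $H$, then $p_H$ is such a convolution
with $d$ factors.
\end{enumerate}
In particular, generating a Gauss group is a definable condition in families.
\end{plem}
\begin{proof}
1) We have $q\subset\Stab(q)$, so this is a Gauss group. A definable subgroup
containing the $p_i$ contains $q$, and hence contains $\Stab(q)$.

2) Let $V_i\subset\mathfrak h$ be the Zariski closure of $\theta_*p_i$. Start
from the identity and convolve on the left by some $p_i$ as long as this raises
the dimension of the Zariski closure $V$ of the image in $\mathfrak h$. After
at most $d$ steps the process stops. Then each $V_i$ lies in a left coset of
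the stabilizer of $V$. By minimality of $H$ this stabilizer is $\mathfrak h$.
So $V=\mathfrak h$, and the convolution is $p_H$ by Lemma \ref{residue-group}.
Further factors do not change it.
\end{proof}

\begin{plem}\label{families}
Let $\mathcal F$ be a definable family of Gauss types in $G$, any finitely many
of which generate a Gauss group. These groups form a directed definable family.
Their union $N$ is therefore definable and limit stably dominated. Every Gauss
type in $N$ concentrates on a member of the family.
\end{plem}
\begin{proof}
We may take the types to be centered. By Lemma \ref{bound} the groups in
question are the groups $\Stab(p_1*\dots*p_d)$, for those
$p_1,\dots,p_d\in\mathcal F$ which all concentrate on this stabilizer. The
last assertion follows from (G2) and directedness.
\end{proof}

An $M$-definable group has \emph{property (Z) over $M$} if every Gauss type
over $M$ in it generates a Gauss group. It has \emph{property (Z)} if this
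holds over all $M$. Both properties pass to subgroups definable over the model
in question.

The first case of the next lemma is the weight argument behind Proposition
\ref{HR-abelian}. The second is Zilber's argument.

\begin{plem}\label{basic}
A Gauss type $p$ over $M$ in $G$ generates a Gauss group if $G$ is commutative,
or if the realizations of $p|M$ lie in $\dcl(M\cup k)$.
\end{plem}
\begin{proof}
Replace $p$ by $p^\pm$. By Lemma \ref{bound} it is enough to find a convolution
power $q$ of $p$ such that $aq$ is the same for all $a\vDash p|M$.

Let $G$ be commutative. Take realizations $a_0,\dots,a_d$ in independent Gauss
extensions $F_0,\dots,F_d$, and let $b$ be their product. The fields $k(F_i)$
are independent over $k(M)$, so by (\ref{abhyankar}) one of them is independent
from $k(Mb)$. By (G3), $b$ is independent from this $F_i$. This says that
$a_ip^{*d}=p^{*(d+1)}$.

In the second case the realizations of the powers of $p$ are interdefinable
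with tuples from $k$. Their transcendence degrees are nondecreasing and
bounded, so some power $q$ has the same degree as $p*q$. If $a\vDash p|M$ and
$b\vDash q|Ma$, then $ab$ has the same degree over $Ma$ as over $M$. So
$aq=p*q$.
\end{proof}

\begin{prop}\label{extension}
Let $N$ be a normal subgroup of $G$ with property (Z) over $M$. Let $p$ be a
Gauss type over $M$ whose image in $G/N$ generates a Gauss group. Then $p$
generates a Gauss group. In particular property (Z) over $M$ is preserved by
extensions.
\end{prop}
\begin{proof}
Replace $p$ by $(p^\pm)^{*d}$. Then $p$ is centered and its image is the
invariant type of a Gauss subgroup of $G/N$. Take independent realizations
$a,a'$ of $p|M$ in a Gauss extension $M'$. The types $ap$ and $a'p$ have the
same image in $G/N$. By Lemma \ref{equality} there is a Gauss extension $F$ of
$M'$ containing realizations $b,b'$ of $p|M'$ such that
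\[ n=(ab)^{-1}a'b'\in N. \]
As $F$ is also a Gauss extension of $M$, the type of $n$ generates a Gauss
group $L$. This group and $p_L$ are over $M$ by Lemma \ref{bound}, and
$n\in n_0L$ for some $n_0\in N(M)$.

Put $q=p*p_L$ and $q'=p*(n_0p_L)$. For $c\vDash p_L|F$ we have $a'b'c=abnc$ and
$nc\vDash n_0p_L|F$. So $a'q=aq'$. This equality then holds for every
independent pair $(a,a')$. Given two realizations $a'$ we can choose $a$
independent from both, so $a'q$ does not depend on $a'\vDash p|M$. As $p$ is
centered, $p\subset\Stab(q)$.

A definable subgroup which contains $p$ contains the type of $n$. Hence it
contains $L$, and hence $q$. Applied to $\Stab(q)$, this shows that $\Stab(q)$
is a Gauss group with invariant type $q$. Applied to any other subgroup, it
shows that $p$ generates $\Stab(q)$.
\end{proof}

\section{Groups of dimension zero}\label{zero}
Fix a definable group $G$, a chart $Z$ and a definable map $f:Z\to G$, all over
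$M$. For $\sigma>0$ let $B_\sigma=\{u\in K^n\mid v(u)\geq\sigma\}$. Put
\[ \alpha(w,u)=f(w)^{-1}f(w+u). \]
Let $r_\sigma$ be the type of $\alpha(w,u)$, for $w$ and $u$ independent and
generic in $Z$ and $B_\sigma$. The $r_\sigma$ form a definable family of Gauss
types.

The identity $\alpha(w,u')=\alpha(w,u)\alpha(w+u,u'-u)$ shows that $r_\sigma$
is centered. Taking $u'$ generic over $w,u$ in it, and using (G1), we also get
the following. If $L$ is a subgroup definable over $M'\supset M$ and $w$ is
generic over $M'$, then
\begin{equation}\label{disc}
r_\sigma\subset L\quad\text{if and only if}\quad\alpha(w,B_\sigma)\subset L.
\end{equation}
So the $\sigma$ with $r_\sigma\subset L$ form a definable final segment of
$\Gamma_{>0}$.

\begin{prop}\label{commuting}
Let $\sigma\in\Gamma(M)$ be positive, and suppose that $r_\tau$ is trivial for
all $\tau>\sigma$. Then for some positive rational $\lambda<1$ the type
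$r_{\lambda\sigma}$ concentrates on an $M$-definable commutative normal
subgroup of $G$.
\end{prop}
\begin{proof}
For $h\in G$ and $w$ generic over $Mh$, put
$D(w)=h\alpha(w,B_{\sigma/2})h^{-1}$ and let $C(w)$ be its centralizer. We
claim that $r_{\lambda\sigma}\subset C(w)$ for some rational $\lambda$ with
$1/2\leq\lambda<1$.

To prove the claim enlarge $M$ so that it contains $h$. Write
$\gamma\ll\delta$ if $m\gamma<\delta$ for all $m\in\mathbb N$. The final
segment $\{\tau\mid r_\tau\subset C(w)\}$ is $M$-definable and does not depend
on $w$. If the claim fails, its infimum is $\sigma-\epsilon_0$ with
$0\leq\epsilon_0\ll\sigma$.

Let $l=d+1$. Take independent generic points $w_0,\dots,w_l$ of $Z$, a model
$M_1\supset M$ containing them, and $s\in M$ with $v(s)=\sigma$. Put
\[ g_i=f(w_i)h^{-1},\qquad y(u)=\alpha(w_0,u),\qquad
|u|=\max(0,\sigma-v(u)), \]
\[ \Pi(u_1,\dots,u_l)=g_1y(u_1)g_1^{-1}\cdots g_ly(u_l)g_l^{-1}. \]
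By hypothesis and (\ref{disc}), $y(u)$ depends only on $u/s$ modulo $\mm$.

\medskip\noindent\emph{Step 1. There is an integer $N\geq2$ with the following
property. If $\Pi(u_1,\dots,u_l)=\Pi(u'_1,\dots,u'_l)$ and all $|u_j|,|u'_j|$
are at most $\sigma/N$, then the coset $y(u_i)C(w_i)$ is definable over $M_1$,
the $y(u_j)$ with $j<i$, and the $y(u_j')$ with $j\leq i$.}

Suppose first that all $|u_j|,|u'_j|\ll\sigma$, and let $t\in B_{\sigma/2}$.
Apply Lemma \ref{moving} to $w_i$ over the model generated by $M$ and the other
$w_j$. Take for $\Delta$ the largest convex subgroup not containing $\sigma$,
and for $c$ the tuple of all $u_j/s$ and $u'_j/s$. The resulting automorphism
fixes all $y(u_j)$ and $y(u'_j)$, and all $g_j$ with $j\neq i$. It sends $g_i$
to $g_i\beta$, where $\beta=h\alpha(w_i,t)h^{-1}$.

So the equality of the two products persists when $g_i$ is replaced by
$g_i\beta$, for any $\beta\in D(w_i)$. By compactness this remains true under a
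bound $\sigma/N$.

Now multiply the equality for $\beta$ on the right by the inverse of the
original equality. The factors with index greater than $i$ cancel, leaving
\[ Pg_i\,\beta y(u_i)\beta^{-1}y(u_i)^{-1}\,(Pg_i)^{-1}
 =P'g_i\,\beta y(u'_i)\beta^{-1}y(u'_i)^{-1}\,(P'g_i)^{-1}. \]
Here $P$ and $P'$ are the products of the first $i-1$ factors. So the listed
parameters determine conjugation by $y(u_i)$ on $D(w_i)$, that is, the coset
$y(u_i)C(w_i)$.

\medskip
By saturation choose $\epsilon_1\ll\dots\ll\epsilon_l\ll\sigma$, with
$\epsilon_1$ greater than every $\gamma\in\Gamma(M_1)$ such that
$\gamma\ll\sigma$. Let $M_2\supset M_1$ contain elements $s_i$ of valuation
$\sigma-\epsilon_i$. Take $u_i$ generic in $B_{\sigma-\epsilon_i}$ over $M_2$.

\medskip\noindent\emph{Step 2. The coset $y(u_i)C(w_i)$ is not definable over
$M_1$ and finitely many elements $y(t_j)$ with $|t_j|\ll\epsilon_i$.}

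Suppose it is, and let $t\in B_{\sigma-\epsilon_i/2}$. Apply Lemma
\ref{moving} over $M_2$ to the generic point $u_i/s_i$ of $\OO^n$. Take for
$\Delta$ the largest convex subgroup not containing $\epsilon_i$, and for $c$
the tuple of the $t_j/s$. We get an automorphism which fixes $M_2$ and the
$y(t_j)$, and sends $u_i$ to $u_i+t$. It must fix the coset, so
$\alpha(w_0+u_i,t)\in C(w_i)$. Since $w_0+u_i$ is generic over $Mw_i$,
(\ref{disc}) gives $r_{\sigma-\epsilon_i/2}\subset C(w_i)$. This contradicts
$\epsilon_0<\epsilon_i/2$.

\medskip\noindent\emph{Step 3. Let $b=\Pi(u_1,\dots,u_l)$. There are
$\gamma_i\in\Gamma(M_1b)$ with $\epsilon_i\leq\gamma_i\leq m\epsilon_i$ for
some $m\in\mathbb N$.}

Suppose $\gamma_j$ has been found for $j<i$. Consider the tuples with
$\Pi(u'_1,\dots,u'_l)=b$, with $|u'_j|\leq\gamma_j$ for $j<i$, and with
$|u'_j|\leq\sigma/N$ for all $j$. Let $\gamma\in\Gamma(M_1b)$ be the infimum of
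$|u'_i|$ over these tuples. The tuple $(u_1,\dots,u_l)$ is among them, so
$\gamma\leq\epsilon_i$. If $\gamma\ll\epsilon_i$, then one of them has
$|u'_i|\ll\epsilon_i$, and Steps 1 and 2 contradict each other. So an integer
multiple of $\gamma$ serves as $\gamma_i$.

\medskip
The $\gamma_i$ lie in distinct archimedean classes, none of which meets
$\Gamma(M_1)$. So they are $d+1$ elements linearly independent modulo
$\Gamma(M_1)$. This contradicts (\ref{abhyankar}), and the claim is proved.

We return to the original $M$. For fixed $\lambda$ the conclusion of the claim
is a definable condition on $h$. By compactness one $\lambda$ works for all
$h$. Put $r=r_{\lambda\sigma}$. Then for every $h$, independent realizations of
$r$ and $hrh^{-1}$ commute.

Let $L_h$ be the subgroup of those $g$ whose centralizer contains the type
$hrh^{-1}$. Let $L=\bigcap_hL_h$, an $M$-definable normal subgroup. We have
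$r\subset L_h$ for all $h$, so $r\subset L$ by Lemma \ref{intersection}. The
centralizer of each element of $L$ contains $r$, so by the same lemma the
centralizer of $L$ contains $r$. Thus $r$ concentrates on the center of $L$.
\end{proof}

\begin{prop}\label{dimension-zero}
In any definable group, a Gauss type of dimension zero generates a Gauss group,
which has dimension zero. In particular groups of dimension zero have property
(Z).
\end{prop}
\begin{proof}
The assertion about the dimension follows from Lemma \ref{bound}(2). Write the
type as $p=f_*q_Z$. It has dimension zero when the field part of $f$ is
constant on $q_Z$. By Lemma \ref{bound}, once the formulas defining $G,Z,f$ are
fixed, the statement for all values of their parameters is a first order
sentence. So we may assume that the parameters lie in a model $M$ with
$\Gamma(M)=\mathbb R$.

Let $I$ be the set of positive real $\sigma$ such that $r_\sigma$ concentrates
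on an $M$-definable normal subgroup with property (Z) over $M$. It is a final
segment. It is also nonempty. Indeed, for generic $w$ the map
$u\mapsto f(w+u)$ on $\mm^n$ has image of dimension zero, so it is constant on
some ball. All the points $w+u$ are generic, so by (\ref{disc}) $r_\sigma$ is
trivial for some $\sigma$. By elementarity $\sigma$ can be taken in
$\Gamma(M)$. Let $\sigma_0=\inf I$.

For $\sigma\in I$, any finitely many $G(M)$-conjugates of $r_\sigma$ generate a
Gauss group. This condition is definable, so the same holds for arbitrary
conjugates. Lemma \ref{families} gives a subgroup $N_\sigma$, defined by a
formula that does not depend on $\sigma$. It is the smallest definable normal
subgroup containing $r_\sigma$. So it has property (Z) over $M$, and it
decreases as $\sigma$ increases.

Let $N$ be the union of the $N_\sigma$ over all $\sigma>\sigma_0$ in $\Gamma$.
By elementarity it is an $M$-definable normal subgroup, and it contains
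$r_\sigma$ for all $\sigma>\sigma_0$. A point of $N$ in a Gauss extension $F$
lies in $N_\sigma$ for some $\sigma>\sigma_0$ in $\Gamma(F)=\mathbb R$. So $N$
has property (Z) over $M$.

Suppose $\sigma_0>0$. By Proposition \ref{commuting} applied to $G/N$, some
$r_{\lambda\sigma_0}$ with $\lambda<1$ concentrates on an $M$-definable normal
subgroup which is commutative modulo $N$. By Lemma \ref{basic} and Proposition
\ref{extension} we get $\lambda\sigma_0\in I$, a contradiction.

So $\sigma_0=0$. By (\ref{disc}), for generic $w$ the coset $f(w)N$ depends
only on $\res w$. By Lemma \ref{basic} the image of $p$ in $G/N$ generates a
Gauss group. By Proposition \ref{extension} so does $p$.
\end{proof}

\section{Groups of positive dimension}\label{positive}
\begin{plem}\label{bounded}
A bounded definable subgroup $Q$ of ${\rm GL}_m(K)$ has property (Z).
\end{plem}
\begin{proof}
For $\gamma>0$ let $Q_\gamma$ be the largest normal subgroup of $Q$ contained
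in $\{g\mid v(g-1)\geq\gamma\}$. As $Q$ is bounded, $Q_\gamma$ is open in $Q$
and $Q/Q_\gamma$ has dimension zero.

Let $p$ be a centered Gauss type over $M$, let $q=p^{*d}$, and let
$a\vDash p|M$. By Proposition \ref{dimension-zero}, Lemma \ref{bound} and (G1),
the types $aq$ and $q$ have the same image in every $Q/Q_\gamma$. A polynomial
has constant valuation on a Gauss type, and it is uniformly continuous on $Q$.
So every polynomial has the same valuation on $aq$ as on $q$. By quantifier
elimination $aq=q$, and Lemma \ref{bound} applies.
\end{proof}

The next lemma adapts the argument of \cite{HP}.

\begin{plem}\label{local}
For every definable group $G$ there are a connected algebraic group $\bH$ of
dimension $\dim G$, a definable open subgroup $U\subset\bH(K)$, and an
injective definable homomorphism $\iota:U\to G$.
\end{plem}
\begin{proof}
Take $M$ uncountable and $(a_1,a_2,a_3)\in G^3$ of maximal dimension over $M$.
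Apply Proposition \ref{configuration} to the field parts of
$a_1,a_2,a_3,a_1a_2,a_2a_3,a_1a_2a_3$, obtaining $\bH,h_1,h_2$. Add to $M$
representatives for the remaining parts of the codes of $a_1,a_2,a_1a_2$,
keeping $(h_1,h_2)$ generic in $\bH^2$. Now $a_1,a_2,a_1a_2$ are interalgebraic
over $M$ with $h_1,h_2$ and $h=h_1h_2$.

Let $F=M(h_1,h_2)^{alg}$ and $\mathfrak n=\{y\mid v(y)>\Gamma(F)\}$. Let $\mu$
be the group of points of $\bH(K)$ congruent to $1$ modulo $\mathfrak n$. For
$\xi,\eta\in\mu$ there is a unique embedding $\tau:F\to K$ over $M$, congruent
to the identity modulo $\mathfrak n$, with $\tau(h_1)=\xi h_1$ and
$\tau(h_2)=h_2\eta$. Indeed such embeddings extend uniquely along separable
algebraic extensions by Hensel's lemma, and also along purely inseparable ones.
The map $\tau$ preserves $v$, so it acts on $G(F)$.

By the same uniqueness, $\tau(a_1)$ depends only on $\xi$, $\tau(a_2)$ only on
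$\eta$, and $\tau(a_1a_2)$ only on $\xi h\eta$. Write
$\tau(a_1)=\iota(\xi)a_1$ and $\xi'=h\eta h^{-1}$. Comparing $(\xi,\eta)$ with
$(\xi\xi',1)$ gives
\[ \iota(\xi)a_1\tau(a_2)=\iota(\xi\xi')a_1a_2. \]
The case $\xi=1$ gives $a_1\tau(a_2)=\iota(\xi')a_1a_2$. So $\iota$ is a
homomorphism on $\mu$. It is injective because $h_1$ is algebraic over the
field part of $a_1$.

For $y\in F$, the element $\tau(y)$ is the only root close to $y$ of a
polynomial depending definably on $\xi,\eta$. So $\iota$ is the restriction of
a definable map. Finally $\mu$ is an intersection of definable open subgroups,
namely small balls in \'etale coordinates at $1$. By compactness $\iota$
extends to an injective homomorphism on one of them.
\end{proof}

Semisimple groups will be given their Chevalley structure, so that $\bS(\OO)$
makes sense. We use a theorem of Tits, Theorem (T) of \cite{prasad}: for $\bS$
simple and adjoint, a proper open subgroup of $\bS(K)$ is bounded. It is proved
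there for real valuations, and it passes to definable subgroups over $K$ by
elementary equivalence.

\begin{prop}\label{semisimple}
Let $G$ be a definable group. There are a definable normal subgroup $G'$ of
finite index, an adjoint semisimple group $\bS$, and a definable surjective
homomorphism $\rho:G'\to\bS(K)$ whose kernel is normal in $G$ and has property
(Z). Each coset of $G'$ contains an element normalizing $\rho^{-1}(\bS(\OO))$.
\end{prop}
\begin{proof}
Divide by a definable normal subgroup with property (Z) of maximal dimension.
By Proposition \ref{extension} we may then assume that $G$ has no such subgroup
of positive dimension. By Proposition \ref{dimension-zero} we may assume
$n=\dim G>0$. Take $\bH,U,\iota$ as in Lemma \ref{local}.

The coset space $G/\iota(U)$ has dimension zero. So for $g\in G$ the group
\[ E_g=\{(\xi,\xi')\in U^2\mid g\iota(\xi)g^{-1}=\iota(\xi')\} \]
has dimension $n$. Let $\mathbf E_g$ be the identity component of its Zariski
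closure. Both projections $\mathbf E_g\to\bH$ are isogenies, and $E_g$ contains
an open subgroup of $\mathbf E_g(K)$.

We first show that $\bH$ is semisimple. Otherwise its largest connected
solvable normal subgroup is nontrivial. Let $\mathbf B$ be the last nontrivial
term of the derived series of that subgroup, and put
$B=\iota(U\cap\mathbf B(K))$. Isogenies respect this construction, so
$\dim(B\cap gBg^{-1})=\dim B>0$ for all $g$. Choose a Gauss type $p\subset B$
of positive dimension.

Given $g_1,\dots,g_l$, the group $B_0=\bigcap_ig_iBg_i^{-1}$ has the dimension
of $B$. Its centralizer $C$ contains every $g_iBg_i^{-1}$. The types
$g_ipg_i^{-1}$ have dimension zero in $C/B_0$, so they generate there a Gauss
group of dimension zero. The inverse image of this group in $C$ has property
(Z), by Lemma \ref{basic} and Propositions \ref{extension} and
\ref{dimension-zero}. So any finitely many conjugates of $p$ generate a Gauss
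group with property (Z). Lemma \ref{families} now gives a definable normal
subgroup of positive dimension with property (Z), against our assumption.

So $\bH$ is semisimple, and after shrinking $U$ we may replace it by its
adjoint group. Then $\bH(K)$ has no nontrivial finite normal subgroup, so
$\mathbf E_g(K)$ is the graph of an automorphism $\phi_g$ of $\bH(K)$. This
automorphism is determined by its germ at $1$, so $g\mapsto\phi_g$ is a
homomorphism.

Apply the isogeny theorem \cite[9.6]{springer} to the two projections. Up to
inner automorphisms they are isomorphisms of Chevalley schemes in
characteristic zero, and finite morphisms defined over the prime field in
positive characteristic. So, up to an inner automorphism, $\phi_g$ belongs to a
fixed countable set of automorphisms preserving $\bH(\OO)$.

Let $G'$ be the normal subgroup of those $g$ for which $\phi_g$ is inner. This
can be tested near $1$, so $G'$ is definable. Its index is countable, hence
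finite by saturation. We obtain a definable homomorphism $G'\to\bH(K)$ which
inverts $\iota$. Its image $Q$ is open and its kernel has dimension zero.

Suppose the projection of $Q$ to a simple factor is unbounded. By Tits' theorem
it is onto. The intersection of $Q$ with that factor is then open and normal,
so it is the whole factor. Hence $Q=\bS(K)\times Q'$, where $\bS$ is the
product of the factors contained in $Q$, and $Q'$ is bounded. Every $\phi_g$
preserves $Q$ and permutes the simple factors, so it preserves this
decomposition.

Let $\rho$ be the resulting map onto $\bS(K)$. Its kernel is normal in $G$, and
it has property (Z) by Lemma \ref{bounded} and Propositions \ref{extension} and
\ref{dimension-zero}. Multiplying $g$ by a suitable element of $G'$ makes
$\phi_g$ preserve $\bS(\OO)$, which gives the last assertion.
\end{proof}

\section{Quotients internal to the value group}\label{quotient}
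A definable set is \emph{internal to $\Gamma$} if it is a definable image of a
subset of some $\Gamma^n$. It is then in definable bijection with such a
subset.

\begin{plem}\label{internal}
A definable set $Y$ is internal to $\Gamma$ if and only if $Y(F)=Y(M)$ for
every $M$ over which it is defined and every Gauss extension $F$ of $M$.
\end{plem}
\begin{proof}
Necessity follows from $\Gamma(F)=\Gamma(M)$. For the converse take $M$
maximally complete, $e\in Y$ and $C=M\cup\Gamma(Me)$. By
\cite[Chapter 12]{HHM2} the type of $e$ over $\acl(C)$ is stably dominated.

If this type is not algebraic, some definable subset of $Y$ maps onto an
infinite $k$-internal set. Over a model $M'$ we then get a definable map from a
subset of $Y$ to $k$ with infinite image. Some point of $Y$ above a generic
element of $k$ lies in a Gauss extension of $M'$, against the hypothesis.

So $e\in\acl(C)$. This equals $\dcl(C)$ by \cite[Section 3.4]{HHM1}, and
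compactness finishes the proof.
\end{proof}

\begin{prop}\label{radical}
Let $A$ be a definable group with property (Z). The union $R(A)$ of its Gauss
subgroups is a definable limit stably dominated subgroup, and $A/R(A)$ is
internal to $\Gamma$.
\end{prop}
\begin{proof}
Enumerate the formulas for pairs $(Z,f)$. Apply Lemma \ref{families} to the
conjugates of the Gauss types in $A$ given by the first $j$ formulas, with
arbitrary parameters. We get an increasing chain of definable, normal, limit
stably dominated subgroups $N_j$. By Lemma \ref{charts} every Gauss type in $A$
concentrates on a coset of some $N_j$.

It is enough to show that some $A/N_j$ is internal to $\Gamma$. For then every
Gauss subgroup has trivial image in it, and $R(A)=N_j$.

Call a definable subset of some $A/N_i$ \emph{thin} if its image in some
$A/N_j$ is internal to $\Gamma$. In a definable family, internality is a
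countable disjunction of definable conditions. So if all members of a definable
family are thin, a single $j$ works for all of them.

We first show that the image of a definable map $C\to A/N_i$ is thin if $C$ has
a definable finite-to-one map to $K$. Let $B\subset K$ be a closed ball. The
points of $C$ above a generic point of $B$ realize Gauss types. So for some $j$
and $m$, their images lie in a fixed subset of $A/N_j$ of size at most $m$. For
given $j,m$ this is a definable condition on $B$, so by compactness one pair
works for all $B$. An element of a Gauss extension $F$ of $M$ either lies in
$M$ or is generic in a closed ball over $M$. So $C(F)$ maps into $(A/N_j)(M)$,
and Lemma \ref{internal} applies.

Now we show by induction on $m$ that the image of a definable map $X\to A$ with
$X\subset K^m$ is thin. The case $m=0$ is trivial. Let $X_t$ be the fibers of
the first coordinate. By induction there is $i$ such that the image $Y_t$ of
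each $X_t$ in $A/N_i$ is internal to $\Gamma$. The parameters witnessing this
can be found in the model $M(t)^{alg}$. So by compactness $Y=\bigcup_tY_t$ is
the image of a partial definable map $g$ on $C\times\Gamma^n$, where $C$ has a
finite-to-one map to $K$.

By the previous case there is $j$ such that all the sets $g(C,\gamma)$ are
internal to $\Gamma$ modulo $N_j$. Let $F$ be a Gauss extension of a model $M'$
containing the parameters. A point in $F$ of the image of $Y$ in $A/N_j$ comes
from $g(C,\gamma)$ for some $\gamma$ in $\Gamma(F)^n=\Gamma(M')^n$. So this
point is defined over $M'$. By Lemma \ref{internal}, $Y$ is thin. Taking $m=d$
shows that $A$ is thin.
\end{proof}

\section{Gauss groups in residue characteristic zero}\label{residue-zero}
In this section $k$ has characteristic zero. We turn a group configuration of
lattices into a group configuration of field elements. To do so we deform each
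lattice to a module over a ring of power series in a variable $T$, and regard
that module as a point of a Grassmannian. The construction is in the spirit of
the Greenberg transform and the Beilinson--Drinfeld Grassmannian.

Let $F=M(x)^{alg}$ be a Gauss extension. The ring $\OO_F$ is the strict
henselization of the valuation ring of $M(x)$. By local uniformization
\cite{zariski}, $\OO_M$ is a directed union of smooth $\mathbb Q$-algebras. So
$\OO_F$ is a directed union of finitely generated $\mathbb Q$-algebras $S$,
each \'etale over $S_0[x]$, where $S_0\subset\OO_M$ is \'etale over a
polynomial ring $\mathbb Q[c]$.

It follows that the $M$-derivations of $F$ preserving $\OO_F$ form a free
$\OO_F$-module $\mathcal D$, with basis the $\partial/\partial x_i$. We say
that $\partial\in\mathcal D$ \emph{fixes} an imaginary
$(\rho,\Lambda,w+\mm\Lambda)$ of $F$ if, on $F$-points,
\[ \partial\rho=0,\qquad\partial\Lambda\subset\Lambda,\qquad
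\partial w\in\mm\Lambda. \]

\begin{plem}\label{derivation}
If $\partial\in\mathcal D$ fixes $e_1$ and $e_2$, then it fixes every
$e\in\dcl(Me_1e_2)$.
\end{plem}
\begin{proof}
Consider the union of the rings $S[[\epsilon]]$. As $S$ is Noetherian, the
valuations of the coefficients of a series attain a minimum. This minimum is a
valuation extending that of $F$. All large $S$ are stable under $\partial$, so
$\exp(\epsilon\partial)$ embeds $F$ in the fraction field of the union. The
embedding fixes $M$ and sends units to units, so it preserves valuations. It is
therefore an elementary map in an algebraically closed extension.

Write $\Lambda=P\OO^m$. Expanding $P^{-1}\exp(\epsilon\partial)P$ and
$P^{-1}(\exp(\epsilon\partial)w-w)$ in powers of $\epsilon$ shows that
$\partial$ fixes an imaginary exactly when $\exp(\epsilon\partial)$ does. The
lemma follows.
\end{proof}

\begin{prop}\label{algebraic}
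Let $H$ be a Gauss group. There are an algebraic group $\bH$, a Gauss subgroup
$\tilde H\subset\bH(K)$, a finite normal subgroup $\Phi\subset H$, and a
definable surjective homomorphism $\tilde H\to H/\Phi$.
\end{prop}
\begin{proof}
Take $M$ uncountable and $\theta$ as in Lemma \ref{residue-group}. For generic
$a\in H$, let $\xi(a)$ be a transcendence basis chosen among the coordinates of
$\theta(a)$. If $x$ has generic residue, the model $M(x)^{alg}$ contains a
generic $a$ with $\xi(a)=\res x$. So any model containing a generic $a$ also
contains a lift $x$ of $\xi(a)$ with $a\in\acl(Mx)$.

Take independent generics $a_1,a_2,a_3$ and put $a_4=a_1a_2$, $a_5=a_2a_3$,
$a_6=a_1a_2a_3$. Every triple which is not a line is independent. Choose lifts
$x_1,x_2,x_3$ as above and let $x=(x_1,x_2,x_3)$. Choose lifts $x_4,x_5,x_6$ in
the Gauss extension $F=M(x)^{alg}$.

Code $a_i$ by $(\rho_i,\Lambda_i,w_i+\mm\Lambda_i)$, with $w_i$ and a basis of
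$\Lambda_i$ in $F_i=M(x_i)^{alg}$. Let $y_i$ be a transcendence basis of
$M(\rho_i)$ over $M$, lying in $\OO$ and with algebraically independent
residues. For nonzero $s,t\in\mm_M$ consider the lattice
\[ L_i=(s\Lambda_i\oplus t\OO^{n}\oplus0)+\OO\cdot(w_i,y_i,1), \]
where $n$ is the length of $y_i$. Then $a_i\in\acl(M,y_i,L_i)$. A derivation
$\partial\in\mathcal D$ preserves $L_i$ exactly when
$\partial\Lambda_i\subset\Lambda_i$, $\partial w_i\in s\Lambda_i$ and
$\partial y_i\in t\OO^n$.

\medskip\noindent\emph{Step 1. For suitable $s,t$, if $\{i,j,l\}$ is a line,
then every $\partial\in\mathcal D$ preserving $L_i$ and $L_j$ preserves $L_l$.}

Let $\mathcal D'$ consist of the derivations in $\mathcal D$ which kill
$y_i,y_j$, preserve $\Lambda_i,\Lambda_j$, and send $(w_i,w_j)$ into
$\Lambda=\Lambda_i\oplus\Lambda_j$. It is free of finite rank. By the Smith
normal form it has a basis $E_1,E_2,\dots$ with the following property, for
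some $b$. The vectors $E_\mu(w_i,w_j)$ with $\mu\leq b$ are part of a basis of
$\Lambda$, and the others lie in $\mm\Lambda$.

By Lemma \ref{derivation}, $a_l$ is fixed by $E_\mu$ for $\mu>b$, and by all of
$\mm_FE_\mu$ for $\mu\leq b$. As $\Gamma(F)$ is dense, $E_\mu w_l\in\Lambda_l$
for $\mu\leq b$. Choose $v(s)>0$ so small that each $E_\mu$ with $\mu>b$ sends
$w_i,w_j,w_l$ into $s\Lambda_i,s\Lambda_j,s\Lambda_l$. An element of
$\mathcal D'$ preserving $L_i$ and $L_j$ then has its first $b$ coordinates
divisible by $s$. So it sends $w_l$ into $s\Lambda_l$. It also fixes $a_l$, so
it preserves $L_l$. One $s$ works for all the lines.

Now choose $v(t)$ so large that $t\mathcal D$ preserves all six lattices. The
residues of $(y_i,y_j)$ are algebraically independent. So any
$\partial\in\mathcal D$ preserving $L_i,L_j$ is the sum of an element of
$t\mathcal D$ and a derivation killing $y_i,y_j$. The latter lies in
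$\mathcal D'$ and preserves $L_i,L_j$, which proves Step 1.

\medskip
Rescale by an element of $M$, so that $L_i=P_i\OO^m$ with $P_i$ a matrix over
$\OO_{F_i}$. By duality of lattices, Step 1 says:
\begin{itemize}
\item[$(*)$] the entries of $P_l^{-1}dP_l$ are $\OO_F$-linear combinations of
the entries of $P_i^{-1}dP_i$, $P_j^{-1}dP_j$ and $dx$.
\end{itemize}
The entries of $dP_i$ are also $\OO_F$-linear combinations of those of $dx_i$.
Write $\prod_i\det P_i$ as a unit times $\delta\in\OO_M$. Choose $S$ and $S_0$
as above, with $\delta\in S_0$. Take $S$ large enough to contain this unit and
its inverse, the $x_i$, the entries of the $P_i$, and the coefficients of all
these linear combinations.

\medskip\noindent\emph{Step 2. The deformation.}

For a model $F'$ let $\OO_{F'}\langle T\rangle$ be the henselization of
$\OO_{F'}[T]$ at $(\mm,T)$. For a tuple $\lambda$ from $\OO_M$, the
substitution $c\mapsto c+\lambda T$ extends uniquely to a homomorphism
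$\varphi:S_0\to\OO_M\langle T\rangle$ which is the inclusion modulo $T$. As
$\delta\neq0$, for general $\lambda$ the reduction of $\varphi(\delta)$ modulo
$\mm$ is nonzero.

Put $D=T\varphi(\delta)$ and let $N$ be the order of its reduction. By
Weierstrass division for henselian rings \cite{lafon}, the quotient
$\OO_{F'}\langle T\rangle/D$ is free over $\OO_{F'}$ with basis
$1,T,\dots,T^{N-1}$.

Let $F'$ be the Gauss extension of $F$ generated by new generic tuples
$x^{(1)},\dots,x^{(N-1)}$. Extend $\varphi$ to $S\to\OO_{F'}\langle T\rangle$,
again equal to the inclusion modulo $T$, by
\[ \varphi(x)=x+x^{(1)}T+\dots+x^{(N-1)}T^{N-1}. \]
Let $X_i$ be the tuple of coefficients of $\varphi(x_i)$ modulo $D$. It
includes $x_i$, since $T$ divides $D$.

Modulo $\mm$, the coefficient of $T^r$ in $\varphi(x_i)$, for $0<r<N$, is
$(\partial x_i/\partial x)x^{(r)}$ plus a term depending only on
$x,x^{(1)},\dots,x^{(r-1)}$. For a triple which is not a line, the residues of
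the $x_i$ are algebraically independent, so their Jacobian has full rank.
Therefore the residues of the three tuples $X_i$ are algebraically independent
over $k(M)$.

Let $\mathcal B=F'\otimes_{\OO_{F'}}\OO_{F'}\langle T\rangle$. The image of
$\varphi(P_i)\mathcal B^m$ in $(\mathcal B/D)^m=(F')^{Nm}$ is a subspace. Let
$\ell_i$ be the corresponding point of the Grassmannian.

The cokernel of $\varphi(P_i)$ on $\OO_{F'}\langle T\rangle^m$ has no
$\OO_{F'}$-torsion. Indeed $\det\varphi(P_i)$ has nonzero reduction, so by
Weierstrass division it is not a zero divisor modulo any element of $\mm_{F'}$.
So $L_i$ is obtained by intersecting the subspace $\ell_i$ with $\OO^{Nm}$ and
setting $T=0$. Putting $e_i=(y_i,\ell_i)$, we get $a_i\in\acl(Me_i)$.

\medskip\noindent\emph{Step 3. The $e_i$ satisfy the hypotheses of Proposition
\ref{configuration}.}

An $M$-derivation $\partial$ of $F'$ extends to $\mathcal B$ with
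$\partial T=0$, and it kills $\varphi(S_0)$. It kills the affine coordinates of
$\ell_i$ exactly when it preserves $\varphi(P_i)\mathcal B^m$. This in turn
says that $\varphi(P_i)^{-1}\partial\varphi(P_i)$ has entries in $\mathcal B$.

Multiply the relations $(*)$ by $\delta$, so that they hold in
$\Omega_{S/S_0}$, and evaluate them on the derivation $\partial\circ\varphi$.
We see that on a line, if $\partial$ kills $\ell_i$ and $\ell_j$ then it kills
$\ell_l$. As the characteristic is zero, $\ell_l$ is algebraic over
$M(\ell_i,\ell_j)$. Also $y_l$ is algebraic over $M(y_i,y_j)$.

If $\partial$ kills $X_i$, then $D$ divides $\partial\varphi(x_i)$, and hence
$\partial\varphi(P_i)$. Then $\partial$ kills $\ell_i$. So
$e_i\in M(X_i)^{alg}$, and Step 2 gives the required independence.

\medskip
Let $\bH,h_1,h_2$ be given by Proposition \ref{configuration}, and let
$h_4=h_1h_2$. The elements $g_i=(h_i,a_i)$ of $\bH(K)\times H$ satisfy
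$g_1g_2=g_4$. Since $g_i$ is a point over $M(X_i)^{alg}$, they are pairwise
independent realizations of Gauss types $p_1,p_2,p_4$. Thus $g_1p_2=p_4$ and
$p_1g_2=p_4$.

Let $E=\Stab(p_2)$. The first equality shows that $p_1$ lies in a left coset of
$E$. The second holds for all realizations $g_2$ of $p_2|M$, so $p_1$ is right
invariant under $E$. Hence $E$ is a Gauss group. It projects onto $H$, because
$a_1$ is generic.

Let $\Phi=\{u\mid(1,u)\in E\}$. For $u\in\Phi(M)$ the pair $(h_1,a_1u)$ has the
same type over $M$ as $(h_1,a_1)$. As $a_1\in\acl(Mh_1)$, the group $\Phi$ is
finite. Let $\tilde H$ be the projection of $E$ to $\bH(K)$. Then $E$ gives the
graph of the required homomorphism.
\end{proof}

\section{Groups definable in $K$}\label{final}
We can now put the pieces together. There is no restriction on the
characteristic except in 3).

\begin{prop}\label{main}
Let $G$ be a group definable in an algebraically closed valued field $K$,
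possibly in imaginary sorts.
\begin{enumerate}
\item There are definable normal subgroups $R\subset A\subset G'$ of $G$ such
that:
\begin{itemize}
\item $R$ is limit stably dominated, and is the largest definable normal
subgroup with this property;
\item $A/R$ is definably isomorphic to a group definable in $\Gamma$;
\item $G'/A$ is definably isomorphic to $\bS(K)$, for an adjoint semisimple
algebraic group $\bS$, possibly trivial;
\item $G/G'$ is finite.
\end{itemize}
\item There is a definable limit stably dominated subgroup $H\supset R$ such
that $H\backslash G/H$ is internal to $\Gamma$.
\item If the residue characteristic is zero, every connected stably dominated
definable subgroup of $G$ is, modulo a finite normal subgroup, a definable
quotient of a stably dominated subgroup of an algebraic group.
\end{enumerate}
\end{prop}
\begin{proof}
1) Take $G',\bS,\rho$ from Proposition \ref{semisimple}. Let $A=\ker\rho$ and
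let $R=R(A)$ be given by Proposition \ref{radical}. Conjugation permutes the
Gauss subgroups of $A$, so $R$ is normal in $G$. Only its maximality remains to
be seen.

A Gauss group has no proper definable subgroup of finite index. So a normal
limit stably dominated subgroup lies in $G'$, and its image under $\rho$ is a
product of simple factors. Every element of this image lies in a Gauss
subgroup, which is bounded. Since a simple factor contains unbounded cyclic
groups, the image is trivial. So the subgroup lies in $A$, and hence in $R$.

2) The group $P=\rho^{-1}(\bS(\OO))$ has property (Z), by Lemma \ref{bounded}
and Proposition \ref{extension}. Put $H=R(P)$. Let $M$ be a model over which
all these data are defined, and let $F$ be a Gauss extension of $M$.

For a maximal torus $\mathbf T$ of the Chevalley scheme we have the Cartan
decomposition $\bS(F)=\bS(\OO_F)\mathbf T(F)\bS(\OO_F)$. This holds for real
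valuations by \cite{BT}, and hence in all models. Since $\Gamma(F)=\Gamma(M)$,
we have $\mathbf T(F)=\mathbf T(\OO_F)\mathbf T(M)$. So
$G'(F)=P(F)G'(M)P(F)$. Each coset of $G'$ contains a point over $M$ normalizing
$P$, and therefore
\[ G(F)=P(F)G(M)P(F). \]
As $P/H$ is internal to $\Gamma$, we have $P(F)=H(F)P(M)=P(M)H(F)$. Hence
$G(F)=H(F)G(M)H(F)$. By Lemma \ref{internal}, $H\backslash G/H$ is internal to
$\Gamma$.

3) This is Lemma \ref{residue-group} together with Proposition \ref{algebraic}.
\end{proof}

One consequence is the analogue for $K$ of the theorem of \cite{BOPP} on
o-minimal groups. Here $G^{00}$ is the smallest type-definable subgroup of
bounded index.

\begin{prop}
For every definable group $G$, the quotient $G/G^{00}$ with the logic topology
is a compact real Lie group.
\end{prop}
\begin{proof}
The invariant type of a Gauss subgroup lies in a single coset of $G^{00}$, so
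the subgroup is contained in $G^{00}$. Thus $R\subset G^{00}\subset G'$. The
image of $G^{00}$ in $\bS(K)$ is normal of bounded index, so it is all of
$\bS(K)$. Hence $G'/G^{00}$ is a continuous quotient of $(A/R)/(A/R)^{00}$,
which is a compact Lie group by \cite{BOPP}.
\end{proof}

Two questions are left open. The proof of 3) uses that Gauss extensions are
unramified, and it gives no information in positive residue characteristic. The
proof of 2) uses coarsenings of the valuation, so it does not settle the
question of \cite{HR} for other metastable theories.

\end{document}
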